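\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{sbprop}[subsubsection]{Proposition}
\newtheorem{sblem}[subsubsection]{Lemma}
\newtheorem{sbcor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{sbdefn}[subsubsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\m}{\mathfrak m}
\newcommand{\sH}{\mathscr H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\GQ}{\Gamma_{\Q}}
\newcommand{\wt}{\widetilde}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1.}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dl}{dlog}

\begin{document}

\title{Swan Ideals of Galois Representations\\ for Arbitrary Valuation Rings}
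\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
K. Kato and V. Thatte defined logarithmic upper ramification groups for a Henselian valuation ring $A$, and showed that on a cyclic extension of degree $p$ they are governed by one ideal of $A$. We extend this theorem to all irreducible Galois representations with finite image. This gives the Hasse--Arf theorem with no hypothesis on the value group, the residue field, the characteristic or the defect. We also compute the filtration of every finite Galois extension by an explicit formula. The main new step is a base change which removes the defect and preserves the filtration.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{A brief summary.}
Throughout, $A$ is a Henselian valuation ring of residue characteristic $p>0$, $K\neq A$ is its field of fractions, and $\bar A$ is the valuation ring of a separable closure $\bar K$. Kato and Thatte \cite{KT} attach to each nonzero proper ideal $I$ of $\bar A$ a closed normal subgroup $G^I_{K,\log}$ of $G_K=\Gal(\bar K/K)$.

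Their Theorem 1.1 computes this filtration on a cyclic extension $L/K$ of degree $p$ with group $\langle\sigma\rangle$. The group $G^I_{K,\log}$ acts non-trivially on $L$ exactly when $I\cap A$ contains the ideal $\sH$ of $A$ generated by the norms $N_{L/K}(\sigma(x)/x-1)$, $x\in L^\times$.

We prove the corresponding statement for all Galois representations.

\begin{thm}\label{main}
Let $\rho$ be an irreducible complex representation of $G_K$ with open kernel, of dimension $d$. There is a unique ideal $\sH(\rho)$ of $A$ such that, for every nonzero proper ideal $I$ of $\bar A$,
$$\rho(G^I_{K,\log})\neq\{1\}\iff I^d\cap A\supset\sH(\rho).$$
\end{thm}

We call $\sH(\rho)$ the {\it Swan ideal} of $\rho$. For a character of order $p$ it is $\sH$. The break of $\rho$ is an ideal of $\bar A$, in general not principal, and the theorem says that its $d$-th power is generated by elements of $A$. The exponent $d$ cannot be lowered, as representations of Swan conductor $1$ over local fields show.

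\subsection{An explicit formula.}
Let $O$ be the valuation ring of an algebraic closure of $\bar K$. Let $L/K$ be a finite Galois extension with group $G$ and wild inertia subgroup $P$. Write $G^I$ for the image of $G^I_{K,\log}$ in $G$.

For a finite subset $S$ of $L^\times$, an {\it $S$-coordinate} is an injection $y:P\to O$, $\tau\mapsto y_\tau$, such that for each $x\in S$ there is a polynomial $Q_x\in O[Y]$ with
$$\tau(x)/x=Q_x(y_\tau)\quad\text{for all }\tau\in P.$$
For $\sigma\in P$ define an ideal of $O$ by
$$\sH_\sigma=\bigcup_S\ \bigcap_y\ \prod_{\tau\in P}(y_\sigma-y_1,\ y_\tau-y_1),$$
where $S$ runs over the finite subsets of $L^\times$ and $y$ over the $S$-coordinates.

\begin{thm}\label{formula}
For every finite Galois extension $L/K$ and every nonzero proper ideal $I$ of $\bar A$,
$$G^I=\{\sigma\in P\mid \sH_\sigma\subset IO\}.$$
\end{thm}

If $L$ is the fixed field of $\ker\rho$, we obtain $\sH(\rho)=A\cap\bigcap_{1\neq\sigma\in P}\sH_\sigma^{\,d}$.

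\subsection{Reduction to extensions without defect.}
The product in the definition of $\sH_\sigma$ is Herbrand's function written with ideals. After one base change, independent of $L$, it becomes the Herbrand function of a monogenic extension.

\begin{thm}\label{universal}
There is a Henselian valued field $K^\natural\supset K$ with the following properties, for every finite Galois extension $L/K$.
\begin{enumerate}
\item[(1)] $L^\natural=LK^\natural$ is a defectless extension of $K^\natural$ with Galois group $G$ and wild inertia subgroup $P$. Its valuation ring is generated by one element over that of $(L^\natural)^P$.
\item[(2)] Let $O^\natural\supset O$ be the valuation ring of an algebraic closure of $K^\natural$, and let $\cJ^\natural_\tau\subset O^\natural$ be the ideal generated by all $\tau(x)/x-1$ with $0\neq x\in L^\natural$. Then
$$\sH_\sigma=O\cap\prod_{\tau\in P}(\cJ^\natural_\sigma+\cJ^\natural_\tau)\quad\text{for all }\sigma\in P.$$
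\end{enumerate}
\end{thm}

The base change cannot be omitted (see \ref{ex1}). We do not treat the non-logarithmic filtration of \cite{KT}.

\subsection{Relation with earlier work.}
For a complete discrete valuation ring, the filtration is that of Abbes--Saito \cite{AS}, and Theorem \ref{main} says that the Swan conductor is an integer. This is classical if the residue field is perfect \cite{Se}. For general residue fields it was proved by Xiao \cite{X1,X2}, except for $p=2$ in mixed characteristic, and it follows from Kato--Saito \cite{KS} if $d=1$. Our proof has no exception at $p=2$. Huber \cite{Hu} treated certain defectless extensions for valuations of rank two.

When defect is allowed, the earlier computations of the filtration known to us concern extensions of degree $p$ \cite{V1,V2,KT} and elementary abelian extensions, for which Novacoski \cite{N1} reads it off from the quotients of degree $p$.

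\subsection{Methodology.}
\subsubsection{Concerning the defect.}
Passing to a maximal immediate extension removes the defect, but it can also remove the ramification. We adjoin pseudo-limits \cite{Kap} one at a time and find a dichotomy. Either a pseudo-limit of least degree leaves the ramification unchanged, or a pseudo-limit taken in an ultrapower lowers the defect. In the second case \L o\'s's theorem controls the ramification.

\subsubsection{Concerning defectless extensions.}
Here we carry over to arbitrary valuations several ideas known for discrete ones. Computing conductors after a generic inseparable base change goes back to Borger \cite{Bo} and Saito \cite{S2,S3}. Our construction in \ref{generic} is modelled on \cite[Section 3]{KS}. Proposition \ref{linear} is an analogue of the additivity theorem in \cite{S2}. Proposition \ref{kato} is an analogue of Kato's Hasse--Arf theorem with differential values \cite{Ka}, and we prove it by adapting an argument of Sen \cite{Sen}.

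\subsection{Outline.}
In Section \ref{s:split} we attach to $L/K$ a set $U(L/K)$ of values. In Section \ref{s:base} we show that it describes the last break, and we eliminate the defect. Section \ref{s:simple} treats monogenic extensions, and Section \ref{s:dl} reduces defectless extensions to them. The three theorems are proved in Section \ref{s:proof}. Section \ref{s:ex} contains two examples.

\subsection{Notation.}\label{notation}
Valuations are written additively. The value group and residue field of $K$ are $\Gamma$ and $k$, and $\GQ=\Gamma\otimes\Q$. The valuation ring of $L$ is $B$. The field of fractions, maximal ideal and residue field of $O$ are $C$, $\m$ and $\kappa$. The set of values of the nonzero elements of an ideal $I$ is $v(I)$.

The $p$-group $P$ consists of the $\tau\in G$ with $\tau(x)/x\in1+\m$ for all $x\in L^\times$. We call $L/K$ {\it totally wild} if $P=G$.

Unless stated otherwise, an {\it extension} $K'$ of $K$ is a Henselian valued field extension. Its objects carry a prime, so that $C'\supset C$ and $L'=LK'$. Henselization is denoted by $(\ )^h$. A valuation on $K(t_1,\dots,t_n)$ is a {\it Gauss valuation} if the value of each polynomial is the least value of its terms.

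Let $\gr K=\bigoplus_{\gamma}\{x\mid v(x)\ge\gamma\}/\{x\mid v(x)>\gamma\}$. Let $\wt K$ be the field of fractions of this domain, and $[x]$ the initial form of $x\in K^\times$. We use the following standard facts.
\begin{itemize}
\item $[\wt L:\wt K]=e(L/K)f(L/K)$.
\item Elements $x_i$ are {\it orthogonal} over $K$, meaning that $v(\sum c_ix_i)=\min v(c_ix_i)$ for all $c_i\in K$, if and only if the $[x_i]$ are linearly independent over $\wt K$.
\item If $K'/K$ is finite and tame, then $\wt{K'}/\wt K$ is separable of degree $[K':K]$.
\item If $L/K$ is totally wild, then $G$ acts trivially on $\wt L$, and $\wt L/\wt K$ is purely inseparable because $[x]^{|G|}=[N_{L/K}x]$.
\end{itemize}

We also use three consequences of quantifier elimination for algebraically closed valued fields \cite[Section 2.1]{HHM}. The extension $C'/C$ is elementary. A definable subset of $\GQ$ is a finite union of points and intervals with end points in $\GQ\cup\{\pm\infty\}$. A definable subset of $\kappa^n$ is constructible.

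\section{Splitting of orders}\label{s:split}

\subsection{Results from \cite{KT}.}\label{review}
Take a finite set $S\subset B$ and a finite set $T\subset A[(y_s)_{s\in S}]$ of relations among its elements. In \cite{KT}, $X(S,T,I)$ is the space of valuation-theoretic points of the unit polydisc over $\bar A$ at which $T$ vanishes modulo $I$. The triple {\it separates} $L/K$ if the points given by the embeddings $L\to\bar K$ lie in different members of a partition into open sets. We say that $L/K$ is {\it bounded by $I$} if some triple separates after a log smooth extension of $K$. This is ``logarithmically bounded'' in \cite[4.2.1]{KT}. A log smooth extension is a composite of finite tame extensions and Henselizations of rational function fields with Gauss valuations \cite[2.1.5, 2.2]{KT}.

Call an $A$-subalgebra of $B$ {\it good} if it is finite, free and of complete intersection over $A$, with field of fractions $L$. We need the following results.
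\begin{enumerate}
\item[(a)] $G^I=\{1\}$ if and only if $L/K$ is bounded by $I$ \cite[Proposition 7.3]{KT}.
\item[(b)] Every finite subset of $B$ lies in a good subalgebra \cite[Theorem 6.2]{KT}. Hence, if some triple separates, so does a presentation of some good subalgebra \cite[4.1.3]{KT}.
\item[(c)] For a presentation $(S,T)$ of a good subalgebra there is $c\ge0$ in $\GQ$ such that $(S,T,I)$ separates exactly when all elements of $v(I)$ exceed $c$. This is \cite[5.4.1 (4)]{KT}, which rests on \cite{S1}.
\item[(d)] The open and closed subsets of $X(S,T,a\bar A)$ are given by the idempotents in the special fibre of the normalization of $\bar A[y_s\ (s\in S),\ t/a\ (t\in T)]$ \cite[5.1, 5.3.4]{KT}.
\item[(e)] $G^I$ does not change if $K$ is replaced by $L^P$.
\end{enumerate}
To see (e), note that $L^P/K$ is log smooth, hence bounded by every $I$. A Galois extension of $K$ containing $L^P$ is bounded by $I$ over $K$ if and only if it is so over $L^P$ \cite[2.3.1, 4.2.2]{KT}. The two groups in question are normal in $G$, so (a) shows that their fixed fields agree.

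\subsection{Orders.}\label{orders}
An {\it order} is a finitely generated $O$-subalgebra $R$ of the ring $O^P$ of functions on $P$. A choice of $n$ generators gives points $z_\tau\in O^n$ for $\tau\in P$. The ideal $\mathfrak a\subset O[Z_1,\dots,Z_n]$ of polynomials vanishing at these points is finitely generated, because $R$ is finite and free over $O$. For $r>0$ in $\GQ$ put
$$X_r=\{z\in O^n\mid v(F(z))\ge r\text{ for all }F\in\mathfrak a\}.$$

\begin{sbdefn}
$R$ {\it splits at $r$} if there are $e_\tau\in C[Z]$, for $\tau\in P$, such that
$$e_\tau(X_r)\subset\m\cup(1+\m),\qquad e_\tau(z_\tau)\in1+\m,\qquad e_\tau(z_\mu)\in\m\quad(\mu\neq\tau).$$
For $r\ge 0$, $R$ {\it splits beyond $r$} if it splits at every $r'>r$, with polynomials whose degrees are bounded independently of $r'$.
\end{sbdefn}

An inclusion $R\subset R_1$ gives a polynomial map from the set $X_r$ of $R_1$ to that of $R$. So both notions are independent of the generators and pass from $R$ to $R_1$.

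Let $\Sigma_D$ be the set of $r$ at which $R$ splits with polynomials of degree at most $D$. It is definable and upward closed. So it is empty or a half-line with end point $c_D\in\GQ$, and it has the same description for the order $O'R$ over any extension $C'$. In particular, for $r'\ge0$ in $\Gamma'_\Q$,
\begin{equation}\label{descent}
O'R\text{ splits beyond }r'\iff R\text{ splits beyond some }r\in\GQ\text{ with }r\le r'.
\end{equation}

\begin{sblem}\label{threshold}
Let $L/K$ be totally wild, let $B_0\subset B$ be good, and let $c$ be as in {\rm(c)}. The order spanned by the functions $\tau\mapsto\tau(x)$, $x\in B_0$, splits beyond $c$ and at no $r\le c$.
\end{sblem}

\begin{proof}
We first check that splitting at $r=v(a)$ is equivalent to separation for $a\bar A$. Given a separation, lift the idempotents of (d) to polynomials $e_\tau$. Conversely, given the $e_\tau$, replace them by $p$-power powers so that they lie in $\bar K[Z]$. By quantifier elimination, the open sets $\{v(e_\tau)\le0\}$ and $\{v(e_\tau-1)\le0\}$ are complementary in $X(S,T,a\bar A)$. These sets give a separation. By (c), therefore, $\bigcup_D\Sigma_D=(c,\infty)$.

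Suppose that $c_D>c$ whenever $\Sigma_D\neq\emptyset$. Let $K'=K(t)^h$, where $\epsilon=v(t)$ is positive and smaller than all positive elements of $\GQ$. The subalgebra $B_0\otimes_AA'$ is good. Over $C'$ the union of the $\Sigma_D$ consists of the values greater than every element of $c+\Q\epsilon$. This set is not of the form $(c',\infty)$, contradicting the first paragraph applied to $K'$.
\end{proof}

\subsection{The sets $U(L/K)$ and $U(\sigma)$.}
For $x\in L^\times$ let $\varphi_x\in O^P$ be the function $\tau\mapsto\tau(x)/x$. The $O$-span $R(L/K)$ of these functions is the filtered union of the orders $R_S=O[\varphi_x\mid x\in S]$. Put
\begin{align*}
U(L/K)&=\{r\in\GQ,\ r\ge0\mid\text{some $R_S$ splits beyond }r\},\\
U(\sigma)&=\bigcup_{\sigma|_M\neq1}U(M/K)\qquad(1\neq\sigma\in P).
\end{align*}
Here and below, $M$ denotes a Galois subextension of $L/K$. If $K'$ is an extension with $P'=P$, then \eqref{descent} gives
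\begin{equation}\label{monotone}
U(M/K)\subset U(M'/K').
\end{equation}
For an injection $y:P\to O$ and $\sigma\ne1$, put
$$u_y(\sigma)=\sum_{\tau\in P}\min\{v(y_\sigma-y_1),\,v(y_\tau-y_1)\}.$$

\begin{sblem}\label{disc}
If $r\in U(\sigma)$, there is a finite set $S\subset L^\times$ such that $u_y(\sigma)\le r$ for every $S$-coordinate $y$.
\end{sblem}

\begin{proof}
Choose $M$ with $\sigma|_M\neq1$ and $S\subset M^\times$ such that the order $R_S$ of $M/K$ splits beyond $r$. Let $y$ be an $S$-coordinate, $Q=(Q_x)_{x\in S}$ and $g=\prod_\tau(Y-y_\tau)$. For $F\in\mathfrak a$, the polynomial $F\circ Q$ is divisible by $g$ in $O[Y]$. On the disc $y_1+(y_\sigma-y_1)O$ we have $v(g)\ge u_y(\sigma)$. So $Q$ maps this disc into $X_{u_y(\sigma)}$, and the image contains $z_1$ and $z_\sigma$.

A polynomial mapping $O$ into $\m\cup(1+\m)$ has integral coefficients and constant reduction. Hence $u_y(\sigma)>r$ is impossible.
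\end{proof}

\section{Base change and elimination of the defect}\label{s:base}

\subsection{Neutral extensions.}
\begin{sbdefn}
An extension $K'/K$ is {\it neutral} for $L$ if $[L':K']=[L:K]$ and, for every $M$, every nonzero $z\in M'$ is a finite sum $\sum c_jz_j$ with $c_j\in K'$, $z_j\in M^\times$ and $v(c_jz_j)\ge v(z)$.
\end{sbdefn}

Neutrality is transitive and is stable under filtered unions. It also makes sense for a non-Henselian $K'$ whose valuation extends uniquely to $L'$. It then passes to $(K')^h$, because Henselization preserves value groups and integral closure commutes with ind-\'etale base change.

\begin{sblem}\label{neutral}
{\rm(1)} If $K'/K$ is neutral for $L$, then $P'=P$, and $U(M'/K')$ is the upward closure of $U(M/K)$ in $\Gamma'_\Q$.

{\rm(2)} If $L/K$ is totally wild, then log smooth extensions and tame algebraic extensions of $K$ are neutral for $L$.
\end{sblem}

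\begin{proof}
(1) We have $\tau(z)/z=\sum(c_jz_j/z)\,\tau(z_j)/z_j$, with integral coefficients whose sum is $1$. Hence $P'=P$ and $R(M'/K')=O'R(M/K)$. Apply \eqref{descent}.

(2) A Gauss valuation on $K(t_1,\dots,t_n)$ extends to a Galois invariant Gauss valuation on $M(t_1,\dots,t_n)$, which is therefore its only extension. Write $z$ with a denominator in $K[t]$ and expand the numerator in monomials. This gives the required sum. If $K'/K$ is finite and tame, then $\wt{K'}$ and $\wt M$ are linearly disjoint over $\wt K$. So an orthogonal basis of $K'/K$ is an orthogonal basis of $M'/M$. The rest follows by transitivity and passage to unions.
\end{proof}

\subsection{Comparison with the upper ramification groups.}
\begin{sbprop}\label{compare}
We have $G^I\neq\{1\}$ if and only if $v(I)\supset U(L/K)$. For $1\neq\sigma\in P$, we have $\sigma\in G^I$ if and only if $v(I)\supset U(\sigma)$.
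\end{sbprop}

\begin{proof}
The second statement follows from the first, applied to all $M$. For the first we may assume by (e) that $L/K$ is totally wild, and we use (a).

Let $r\in U(L/K)\smallsetminus v(I)$, and let $R_S$ split beyond $r$. Take $K'=K(s_x\mid x\in S)^h$ with the Gauss valuation $v(s_x)=v(x)$. Choose a good subalgebra of $B'$ containing all $x/s_x$. Its order contains $O'R_S$, so its constant $c$ is at most $r$ by Lemma \ref{threshold}. By (c), $L/K$ is bounded by $I$.

Conversely, let $L/K$ be bounded by $I$. By (b) and (c), there are a log smooth $K'$ and a good subalgebra of $B'$ whose constant $c$ is smaller than all elements of $v(I)$. Its order lies in $R(L'/K')$, so $c\in U(L'/K')$ by Lemma \ref{threshold}. By Lemma \ref{neutral}, $U(L/K)$ contains some $r\le c$, and $r\notin v(I)$.
\end{proof}

It follows that $U(\sigma)$ does not change if $K$ is replaced by $L^P$, and that $U(L/K)=\bigcap_{\sigma\ne1}U(\sigma)$ if $P\neq\{1\}$.

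\subsection{Extensions inside an ultrapower.}
A star denotes the ultrapower with respect to a fixed ultrafilter.

\begin{sblem}\label{ultra}
If $K\subset K'\subset K^*$, then $G'=G$, $P'=P$, and
$$U(M/K)\subset U(M'/K')\subset U(M/K)^*.$$
\end{sblem}

\begin{proof}
By \L o\'s's theorem, $L^*=LK^*$ has Galois group $G$ and wild inertia subgroup $P$ over $K^*$. This gives $G'=G$ and $P'=P$. The first inclusion is \eqref{monotone}.

Let $R_S$, with $S\subset(M')^\times$, split beyond $r$. Then there are integral polynomials $F_1,\dots,F_m$ vanishing at the points $z_\tau$, such that for every $r'>r$ there are $e_\tau$ of degree at most $D$ with the required values on $\{z\mid v(F_i(z))\ge r'\text{ for all }i\}$. Once $m$, $D$ and the degrees of the $F_i$ are fixed, this is a first order property of $(z_\tau)$ and $r$.

It holds in $C'$, hence in $C^*$, hence for almost all components $S_\lambda\subset M^\times$ and $r_\lambda\in\GQ$. Any polynomials $F_i\in\mathfrak a$ define a set containing $X_{r'}$. So $r_\lambda\in U(M/K)$ for almost all $\lambda$.
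\end{proof}

\subsection{Elimination of the defect.}
\begin{thm}\label{elim}
For every finite Galois extension $L/K$ there are extensions $K=K_0\subset K_1\subset\dots\subset K_s$ such that $LK_s/K_s$ is defectless and each step is of one of the following types.
\begin{enumerate}
\item[(N)] $K_{i+1}/K_i$ is immediate and neutral for $LK_i$.
\item[(U)] $K_{i+1}$ is contained in an ultrapower of $K_i$.
\end{enumerate}
The groups $G$ and $P$ are unchanged, and $U(MK_s/K_s)\cap\GQ=U(M/K)$ for every $M$.
\end{thm}

\begin{proof}
The last sentence follows from Lemmas \ref{neutral} and \ref{ultra}. Recall that a valued field is {\it maximal} if it has no proper immediate extension. Maximal fields are Henselian, and their finite extensions are maximal and defectless.

\claim{1} If $K$ is not maximal, it has either a proper extension of type (N), or an extension of type (U) which strictly lowers the defect of $L/K$.

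\medskip
By \cite[Theorem 4]{Kap} there is a pseudo-convergent sequence $(a_\lambda)$ in $K$ with no pseudo-limit in $K$. The values $\gamma_\lambda=v(a_{\lambda+1}-a_\lambda)$ increase strictly. A pseudo-limit is an element $\theta$ with $v(\theta-a_\lambda)=\gamma_\lambda$ for all $\lambda$. Let $m(M)\le\infty$ be the least degree over $M$ of a pseudo-limit in $C$. Thus $m(L)\le m(M)\le m(K)$ and $m(K)>1$.

Choose an ultrafilter containing all final segments of the index set. Put $a=(a_\lambda)\in K^*$ and $\gamma=(\gamma_\lambda)\in\Gamma^*$. Then $a$ is a transcendental pseudo-limit, $\gamma\notin\GQ$, and $v(a-\theta)=\gamma$ for each pseudo-limit $\theta\in C$.

Let $0\neq g\in M[X]$ have degree less than $m(M)$. No root $\alpha$ of $g$ is a pseudo-limit, so $v(a_\lambda-\alpha)<\gamma_\lambda$ for large $\lambda$. Factoring $g$, we see that for large $\lambda$ and any pseudo-limit $\theta$, the Taylor expansion satisfies
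\begin{equation}\label{taylor}
g(\theta)=\sum_jg_j(\theta-a_\lambda)^j,\qquad g_j\in M,\qquad v(g_j(\theta-a_\lambda)^j)>v(g_0)\quad(j>0).
\end{equation}

{\it Case 1: $m(L)=m(K)$.} Let $\theta$ be a pseudo-limit of degree $m(K)$ over $K$, or let $\theta=a$ if $m(K)=\infty$. It has the same degree over every $M$. Every nonzero element of $M(\theta)$ is some $g(\theta)$ as above, divided by an element of $K(\theta)$. By \eqref{taylor}, $K(\theta)^h$ is immediate over $K$ and neutral for $L$.

{\it Case 2: $m(L)<m(K)$.} Both numbers are then finite. Let $f$ be the minimal polynomial over $M$ of a pseudo-limit of degree $m(M)$. As $M$ is Henselian, all roots of $f$ are pseudo-limits, so $v(f(a))=m(M)\gamma$. Expanding polynomials in powers of $f$ and using \eqref{taylor}, we find that the value group of $M(a)$ is $\Gamma_M\oplus\Z\,m(M)\gamma$. For $K'=K(a)^h\subset K^*$ this gives
$$e(L'/K')=e(L/K)\,m(K)/m(L)>e(L/K).$$
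The degree is unchanged. The residue degree does not decrease, since linear independence over $k$ persists over $k^*$. So the defect drops, and Claim 1 is proved.

\medskip
Now apply steps of type (N) transfinitely, taking unions at limit ordinals. The process stops, because immediate extensions have bounded cardinality. The result is a single extension of type (N), and the defect has not increased. If this field is maximal, we are done. Otherwise Claim 1 gives a step of type (U), and we conclude by induction on the defect.
\end{proof}

\section{Simple extensions}\label{s:simple}

We call $L/K$ {\it simple} if it is totally wild and $B=A[y]$ for an element $y$ whose residue class $\bar y$ has degree $N=[L:K]$ over $k$. In this section $L/K$ is simple and $N>1$. Then $1,y,\dots,y^{N-1}$ are orthogonal and $\wt L=\wt K(\bar y)$. Let $g$ be the minimal polynomial of $y$.

\subsection{Herbrand's formula.}
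For $\tau\neq1$ put $\delta(\tau)=[\tau y-y]$ and $i(\tau)=v(\tau y-y)$, and put $i(1)=\infty$. An element of $B$ with residue class $\bar y$ has the form $y+\pi Q(y)$ with $\pi\in A\cap\m$ and $Q\in A[Y]$, so it gives the same $\delta$. As $G$ acts trivially on $\wt L$, it follows that $\delta$ is a class function.

The identity $\tau\mu y-y=\tau(\mu y-y)+(\tau y-y)$ gives the following rules.
\begin{itemize}
\item $\delta(\tau\mu)=\delta(\mu\tau)=\delta(\mu)$ if $i(\tau)>i(\mu)$.
\item $\delta(\tau^m)=m\delta(\tau)$ if $p\nmid m$.
\item The elements $\tau\neq1$ with maximal $i(\tau)$ form, together with $1$, a subgroup $E$. The map $\delta$ embeds $E$ in the additive group of $\wt L$, and $E$ is central.
\end{itemize}
Fix $1\neq\sigma_0\in E$ and put
$$\Theta=\delta(\sigma_0)\prod_{\tau\neq1}\delta(\tau)=[(\sigma_0y-y)g'(y)].$$
We regard $y$ as the function $\tau\mapsto\tau y$. The degree of $\Theta$ is $c_y=u_y(\sigma_0)$.

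For a subgroup $H\subset G$ let $y_H=\prod_{\mu\in H}\mu y$. Its residue class $\bar y^{|H|}$ has degree $[G:H]$, so the valuation ring of $L^H$ is $A[y_H]$. Thus $L/L^H$ is simple, and so is $L^H/K$ if $H$ is normal. The next lemma refines \cite[IV, Proposition 3]{Se}.

\begin{sblem}\label{tate}
For $\tau\notin H$ we have $[\tau y_H-y_H]=\prod_{\mu\in H}\delta(\tau\mu)$.
\end{sblem}

\begin{proof}
Write $g_H=\prod_{\mu\in H}(Y-\mu y)=Y^{|H|}-y_H+\pi Q(y_H,Y)$, with $\pi\in A\cap\m$ and $Q$ a polynomial over $A$. Then
$$\prod_{\mu\in H}(y-\tau\mu y)=(\tau g_H-g_H)(y)\in-(\tau y_H-y_H)(1+\m).$$
Take initial forms, noting that $(-1)^{|H|}=-1$ in $\F_p$.
\end{proof}

\begin{sbprop}\label{herbrand}
We have $U(\sigma)=[u_y(\sigma),\infty)$ for $\sigma\neq1$, and $U(L/K)=[c_y,\infty)$.
\end{sbprop}

\begin{proof}
Since $L^\times=K^\times B^\times$, we have $R(L/K)=O[y]$. So $y$ is an $S$-coordinate for every $S$, and $U(\sigma)\subset[u_y(\sigma),\infty)$ by Lemma \ref{disc}.

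Suppose that $v(g(z))>c_y$, and let $\mu y$ be a root of $g$ nearest to $z$. Then $v(z-\mu y)>i(\sigma_0)$. The Lagrange polynomials $e_\tau=g(Y)/((Y-\tau y)g'(\tau y))$ therefore satisfy $e_\mu(z)\in1+\m$, and $e_\tau(z)\in\m$ for $\tau\neq\mu$. Hence $c_y\in U(L/K)$.

Apply this to $L^H/K$, where $H=\{\tau\mid i(\tau)>i(\sigma)\}$. By Lemma \ref{tate},
$$c_{y_H}=|H|\,i(\sigma)+\sum_{\tau\notin H}i(\tau)=u_y(\sigma).$$
So $u_y(\sigma)\in U(\sigma)$.
\end{proof}

\subsection{Sen's congruences for initial forms.}
\begin{sblem}\label{sen}
Let $G=\langle\tau\rangle$ be cyclic. Put $\delta_j=\delta(\tau^{p^j})$ and $\wt L_j=\wt K(\bar y^{p^j})$. If $1<p^j<N$, then $\delta_j/\delta_{j-1}\in\wt L_j$.
\end{sblem}

\begin{proof}
We use induction on $j$, for all simple cyclic extensions at once. The induction hypothesis gives $\delta_l/\delta_{j-1}\in\wt L_{l+1}$ for $l<j$. Applied to $\langle\tau^p\rangle$, it gives $\zeta=\delta_j/\delta_{j-1}\in\wt L_{j-1}$. Both statements are trivial if $j=1$.

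Let $V_l$ be the $\wt K$-span of the $\bar y^m$ with $0<m<N$ and $m$ exactly divisible by $p^l$. It is a vector space over $\wt L_{l+1}$, and
$$\wt L=\wt L_j\oplus V,\qquad V=\bigoplus_{l<j}V_l.$$
Suppose that $\zeta\notin\wt L_j$. Then there is $m_0=bp^{j-1}$, with $0<b<p$, such that $\bar y^{m_0}\zeta\notin V$. Put
$$z=\prod_{0\le l<m_0}\tau^{pl}y,\qquad x=\sum_{0\le l<p}\tau^lz,\qquad x_m=\prod_{0\le l<m}\tau^ly.$$
The $x_m$ with $0\le m<N$ form an orthogonal basis of units, and $x\in\m$. So $x=\sum c_mx_m$ with $c_m\in A\cap\m$. Multiplying $(\tau^p-1)z=(\tau-1)x$ by $y$, we get
$$z\,(\tau^{bp^j}y-y)=\sum_{0<m<N}c_mx_m(\tau^my-y).$$
The left side has initial form $b\,\delta_{j-1}\bar y^{m_0}\zeta$. On the right, the terms with $p^j\mid m$ have larger value. If $m=m'p^l$ with $l<j$ and $p\nmid m'$, then
$$[x_m(\tau^my-y)]=m'\bar y^m\delta_l\in\delta_{j-1}V_l.$$
These elements are linearly independent over $\wt K$. So the initial form of the right side lies in $\delta_{j-1}V$, a contradiction.
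\end{proof}

\begin{sbprop}\label{kato}
If $G$ has a faithful irreducible representation of dimension $d$, then $|E|=p$ and $\Theta^d\in\wt K$.
\end{sbprop}

\begin{proof}
The centre of $G$ is cyclic, so $|E|=p$. If $G$ is cyclic of order $p^{n+1}$, then up to a factor in $\F_p^\times$,
$$\Theta=\delta_0^{p^{n+1}}\prod_{j=1}^n(\delta_j/\delta_{j-1})^{p^{n+1-j}}.$$
This lies in $\wt K$ by Lemma \ref{sen}.

In general, since $G$ is a $p$-group, the representation is induced from a character $\chi$ of a subgroup $H$ of index $d$. The central element $\sigma_0$ acts by a scalar different from $1$. So it lies in $H$ but not in $H_0=\ker\chi$. For $1\neq\mu\in H_0$ we have $\mu\notin E$, hence $\delta(\sigma_0\mu)=\delta(\mu)$.

By Lemma \ref{tate}, $\delta(\sigma_0)\prod_{1\neq\tau\in H}\delta(\tau)$ is therefore the element $\Theta$ of the cyclic extension $L^{H_0}/L^H$. So it lies in $\wt{L^H}$. By the same lemma, $\prod_{\tau\notin H}\delta(\tau)$ is the initial form of $\prod_{\tau H\neq H}(\tau y_H-y_H)\in L^H$. Thus $\Theta\in\wt{L^H}$, and this field is purely inseparable of degree $d$ over $\wt K$.
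\end{proof}

\section{Defectless extensions}\label{s:dl}

In \ref{pres}--\ref{form}, $L/K$ is totally wild and defectless of degree $N=p^n>1$.

\subsection{A presentation.}\label{pres}
Choose a tower $K=L_0\subset\dots\subset L_n=L$ with steps of degree $p$, and $x_i\in L_i^\times$ with $[x_i]\notin\wt{L_{i-1}}$. The monomials $x^\alpha$ with $0\le\alpha_i<p$ form an orthogonal basis of $L$. Write $x_i^p=\sum_\alpha c_{i\alpha}x^\alpha$, where only $x_1,\dots,x_i$ occur, and put
$$f_i=X_i^p-\sum_\alpha c_{i\alpha}X^\alpha\in K[X],\qquad F_i=x_i^{-p}f_i(x_1Z_1,\dots,x_nZ_n)\in B[Z].$$
Then $O[Z]$ is free of rank $N$ over $O[F_1,\dots,F_n]$. The $N$ points $z_\tau=(\tau x_i/x_i)_i$ are zeros of $F$. Hence $R=O[Z]/(F)$ is the order generated by the $\varphi_{x_i}$, and orthogonality gives $R=R(L/K)$.

Over $K'=K(s_1,\dots,s_n)^h$, with the Gauss valuation $v(s_i)=v(x_i)$, the subalgebra $A'[x_1/s_1,\dots,x_n/s_n]$ is good and has order $O'R$. By Lemma \ref{threshold} there is $c\in\GQ$ such that $R$ splits beyond $c$ and at no $r\le c$. Thus
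$$U(L/K)=[c,\infty).$$
For $\tau\ne1$ the disc $z_1+(z_\tau-z_1)O$ lies in $X_r$ for small $r>0$. As in Lemma \ref{disc}, this shows that $c>0$.

\subsection{The special fibre at the last break.}
Fix $a\in O$ with $v(a)=c$ and put $T_i=F_i/a$. Then $X_c$ is the inverse image of $O^n$ under the finite map $T:C^n\to C^n$. Let $\cA$ be the integral closure of $O[T]$ in $C[Z]$.

\begin{sbprop}\label{linear}
There are $h\in\cA$ and $b_1,\dots,b_n\in O$, not all in $\m$, such that
$$h^p-h\equiv\sum_ib_iT_i\pmod{\m\cA}.$$
\end{sbprop}

\begin{proof}
The characteristic polynomial of $h\in C[Z]$ over $C[T]$, evaluated at a point, has as its roots the values of $h$ on the fibre. So $\cA=\{h\mid h(X_c)\subset O\}$. Put $\bar X=\operatorname{Spec}\cA/\m\cA$, a scheme over $\Aff^n_\kappa$.

Every $\kappa$-point of $\bar X$ over the reduction of $T^0\in O^n$ is the reduction of a point of $X_c$ over $T^0$. Otherwise some $h\in\cA$ would reduce to $1$ at this point and to $0$ on the fibre over $T^0$, contradicting its characteristic equation. In particular, the fibres of $\bar X$ have at most $N$ points over $\kappa$.

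\claim{2} Let $K'$ be an extension of $K$, and let $t_i\in K'$ satisfy $v(t_i)>pv(x_i)+c$. Then $f(X)=t$ has $N$ distinct solutions in $(L')^n$.

\medskip
We work over $C'$. The solutions correspond to a fibre of $F$ lying in some $X_r$ with $r>c$. Suppose that $e(X_r)\subset\m'\cup(1+\m')$. The reduced characteristic polynomial of $e$ takes only finitely many values on affine space, so it is constant. Hence the number of points of a fibre at which $e\equiv1$, counted with multiplicity, is the same as in the fibre $\{z_\tau\}$.

Applied to $e_\tau$ and to $e_\tau e_\mu$, this shows that our fibre consists of $N$ distinct simple points, one for each $e_\tau$. Applied to $e_\tau\cdot\theta(e_\tau)$, it shows that each point is fixed by every $\theta\in\operatorname{Aut}(C'/L')$. Simple points are separable, so they are defined over $L'$. This proves Claim 2.

\medskip
Now take $K'=K(t_1,\dots,t_n)^h$ with the Gauss valuation $v(t_i)=pv(x_i)+c+\epsilon$, where $\epsilon$ is a positive infinitesimal as in Lemma \ref{threshold}. Let $v_0$ be the coarsening of $v$ on $C'$ by the convex subgroup $\Q\epsilon$. It extends the valuation of $C$. The elements $T_i^0=t_i/(ax_i^p)$ are $v_0$-units whose residues are algebraically independent over $\kappa$.

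\claim{3} Over a dense open subset of $\Aff^n_\kappa$, the fibres of $\bar X$ have $N$ points.

\medskip
Let $V$ be the $v_0$-valuation ring of $CK'=C(t)^h$. It is ind-\'etale over $O[T]$ via $T\mapsto T^0$. So Claim 2 gives $\cA\otimes_{O[T]}V=V^N$. Choose $h_1,\dots,h_N\in\cA$ forming a basis of $V^N$. Then $\Delta=\det\operatorname{Tr}(h_ih_j)\in O[T]$ has nonzero reduction. On a fibre with points $w_1,\dots,w_N$ we have $\Delta=\det(h_i(w_j))^2$. Where $\Delta$ is a unit, these points therefore have distinct reductions. This proves Claim 3.

\claim{4} Every translation of $\Aff^n_\kappa$ lifts to an endomorphism of $\bar X$ which is surjective on $\kappa$-points.

\medskip
Let $x'\in(L')^n$ solve $f(x')=t$. The only zero of the reduction of $F$ is $(1,\dots,1)$, so $v_0(x'_i-x_i)>v(x_i)$. The $x^\alpha$ remain orthogonal over $K'$. Hence $x_i'-x_i=\sum_\alpha\phi_{i\alpha}x^\alpha$, with $\phi_{i\alpha}\in K'$ and all terms of $v_0$-value greater than $v(x_i)$. Put
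$$\Phi_i(Z)=Z_i+\sum_\alpha(\phi_{i\alpha}x^\alpha/x_i)Z^\alpha.$$
Then $\Phi(z_\tau)=(\tau x_i'/x_i)_i$. So $F\circ\Phi-F-aT^0$ vanishes at all $z_\tau$, and its coefficients have positive $v_0$-value. As $F$ generates the ideal of these points, there is a polynomial matrix $W$ with
\begin{equation}\label{flow}
F\circ\Phi=aT^0+WF,\qquad \Phi\equiv Z,\qquad W\equiv1,
\end{equation}
the congruences being modulo the maximal ideal of $v_0$.

The residues of those $T^0$ for which \eqref{flow} is solvable in these degrees form a definable set over $C$. Over $(C',v_0)$ it contains a generic point. So over $C$ it contains a dense open subset of $\kappa^n$.

For a solution over $O$, the map $\Phi$ permutes $O^n$ by Hensel's lemma, and it permutes $X_c$ by \eqref{flow}. Thus $h\mapsto h\circ\Phi$ lifts translation by the residue of $T^0$, as required. Every element of $\kappa^n$ is a sum of two elements of a given dense open set, so Claim 4 follows.

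\medskip
By Claims 3 and 4, all fibres of $\bar X$ have $N$ points. At any point of $\kappa^n$ we can therefore choose $h_1,\dots,h_N$ so that $\Delta$ does not vanish there. Then $\cA[1/\Delta]$ is free on the $h_i$ with invertible discriminant. So $\bar X\to\Aff^n_\kappa$ is finite \'etale of degree $N$. It is not a trivial covering, since otherwise lifting its idempotents would split $R$ at $c$.

The construction of $\Phi$, applied over $K$ to $t=0$ and $x'=\sigma x$, gives an endomorphism of this covering which sends $z_\tau$ to $z_{\tau\sigma}$. So $\bar X$ is a non-trivial torsor under a $p$-group. Consequently
$$\Xi=\ker\big(H^1(\Aff^n_\kappa,\Z/p)\to H^1(\bar X,\Z/p)\big)$$
is finite and nonzero. By Claim 4 it is stable under translations.

Represent a nonzero class of $\Xi$, by Artin--Schreier theory, by a polynomial $Q(T)$ none of whose monomials is a $p$-th power. It remains to show that the degree $m$ of $Q$ is $1$.

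The translations fixing the class form a subgroup of finite index in $\kappa^n$, which is Zariski dense. So the Artin--Schreier covering of $\Aff^{2n}_\kappa$ defined by $Q(T+T')-Q(T)-Q(T')$ is trivial on a dense set of fibres of the projection to $T'$. It is also trivial on $T=0$. If it were connected, its generic fibre would be connected with a rational point, hence geometrically connected. The same would then hold for the fibres over a dense open set \cite[9.7.7]{EGA}, a contradiction. Therefore
$$Q(T+T')-Q(T)-Q(T')=q^p-q$$
for a polynomial $q$ of degree less than $m$.

Let $Q_m$ be the leading form of $Q$. Differentiating in $T_i$ and comparing terms of degree $m-1$, we find that $\partial Q_m/\partial T_i$ is invariant under translation, hence constant. One of these derivatives is nonzero, so $m=1$.
\end{proof}

\subsection{A differential form.}\label{form}
Let $\tilde f_i=X_i^p-\sum[c_{i\alpha}]X^\alpha$, summed over the $\alpha$ with $v(c_{i\alpha}x^\alpha)=pv(x_i)$. Comparing dimensions gives $\wt L=\wt K[X]/(\tilde f)$, with $X_i\mapsto[x_i]$. Put $\beta_i=\bar b_i/[ax_i^p]\in\wt C$.

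Substitute $Z=z_1+as\,\mathbf e_j$ in Proposition \ref{linear}, where $s$ is a variable and $\mathbf e_j$ is a standard basis vector. This maps $\cA$ into $O[s]$. The right side reduces to a constant multiple of $s$. Such a polynomial has the form $q^p-q$ only if it is zero. Thus
\begin{equation}\label{horizontal}
\sum_i\beta_i\frac{\partial\tilde f_i}{\partial X_j}([x])=0\qquad(1\le j\le n).
\end{equation}

The $\tilde f_i$ form a basis of $(\tilde f)/(\tilde f)^2$. The map $\mathrm d$ from this module to $\wt L\otimes\Omega^1_{\wt K[X]/\F_p}$ is injective, because the field $\wt L$ is formally smooth over $\F_p$. Together with \eqref{horizontal}, this shows that
$$\omega=\sum_i\beta_i\otimes\mathrm d\tilde f_i\quad\text{is a nonzero element of}\quad\wt C\otimes_{\wt K}\Omega^1_{\wt K}.$$

Choose $t_j\in K^\times$ such that the $[t_j]$ form a $p$-basis of $\wt K$. For instance, lift a $p$-basis of $k$ and a basis of $\Gamma/p\Gamma$. For $x\in K^\times$, the form $\dl[x]$ is a $k$-linear combination of the $\dl[t_j]$. Hence
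\begin{equation}\label{omega}
\omega=\sum_j\omega_j\dl[t_j],\qquad\omega_j\in\gr C\text{ homogeneous of degree }-c.
\end{equation}

\subsection{Generic extensions.}\label{generic}
\begin{sbdefn}
An extension $K'/K$ is {\it generic} if it satisfies the following two conditions.
\begin{enumerate}
\item[(i)] $K'$ is maximal, $\Gamma'=\Gamma[1/p]$ and $[k':(k')^p]=p$.
\item[(ii)] There are a $p$-basis $([t_j])$ of $\wt K$ and a derivation $\partial$ of $\wt{K'}$ such that the elements $w_j=\partial[t_j]/[t_j]$ are algebraically independent over $\wt K$.
\end{enumerate}
\end{sbdefn}

\begin{sblem}\label{exists}
There is an extension $K'/K$ such that, for every finite tame $K_1/K$, we have $[K_1K':K']=[K_1:K]$ and $K_1K'/K_1$ is generic.
\end{sblem}

\begin{proof}
Give $K(u,(u_j)_j)$ the Gauss valuation in which all variables have value $0$. The field $\wt K(u,(u_j)_j)$ has a $p$-basis consisting of $u$, the $u_j$ and the $[t_j]/(u+u_j)$. Adjoin compatible systems of $p$-power roots of all $u_j$ and all $t_j/(u+u_j)$. Let $K'$ be a maximal immediate extension of the result.

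By a degree count at each finite stage, $\wt{K'}$ is obtained from $\wt K(u,(u_j)_j)$ by adjoining the corresponding roots. So it has the $p$-basis $\{u\}$, which gives (i). For $\partial=\mathrm d/\mathrm du$ we get $w_j=1/(u+u_j)$, which gives (ii).

Finally, $\wt K$ is separably closed in $\wt{K'}$. So $\wt{K_1}\otimes_{\wt K}\wt{K'}$ is a field, and it equals $\wt{K_1K'}$ by a degree count. Both $p$-bases and derivations pass to separable algebraic extensions, so $K_1K'/K_1$ is generic.
\end{proof}

\begin{sbprop}\label{preserve}
Let $L/K$ be totally wild and defectless, with $L\neq K$, and let $K'/K$ be generic. Then $L'/K'$ is simple with group $G$, and $U(L'/K')=U(L/K)$. If the subgroup $E$ attached to $L'/K'$ has order $p$, then its element $\Theta$ satisfies
$$\Theta\cdot\sum_j\omega_jw_j\in\wt{K'}.$$
\end{sbprop}

\begin{proof}
If $P'\neq G$, some subextension $M/K$ of degree $p$ becomes tame over $K'$. But $\wt M=\wt K(\eta^{1/p})$ with $\mathrm d\eta\neq0$, and $\partial\eta\neq0$ by (ii). So $\wt{M'}/\wt{K'}$ is inseparable, a contradiction. Thus $P'=G$. By (i), $L'/K'$ has no defect and has ramification index $1$, and its residue extension is generated by one element. So it is simple. Let $y$ and $g$ be as in Section \ref{s:simple}.

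Write $x_i=\psi_i(y)$, where $\psi_i\in K'[Y]$ has coefficients of value at least $v(x_i)$. Then $f_i(\psi(Y))=g(Y)q_i(Y)$, where $q_i\in K'[Y]$ has coefficients of value at least $pv(x_i)$. Taking the graded components of these degrees gives
$$\tilde f_i(\tilde\psi(Y))=(Y^N-\xi)\,\tilde q_i(Y)\quad\text{in }\wt{K'}[Y],\qquad\xi=\bar y^N\in k'.$$
Apply $\partial$ to the coefficients, put $Y=\bar y$, multiply by $\beta_i$ and sum over $i$. By \eqref{horizontal} we obtain
\begin{equation}\label{pairing}
\sum_j\omega_jw_j=-\partial\xi\cdot\bar b/[a],\qquad b=\sum_ib_iq_i(y)/x_i^p\in O'.
\end{equation}
The left side is nonzero by (ii). So $b$ is a unit.

Choose $\pi\in\m'$ with $\sum_{\tau\in G}\min\{v(\pi),i(\tau)\}=c$. Then $g(y+\pi s)/a\in O'[s]$. Its reduction $g_0$ has degree $\#\{\tau\mid i(\tau)\ge v(\pi)\}\ge1$. The substitution $Z_i=\psi_i(y+\pi s)/x_i$ maps $O[T]$, and hence $\cA$, into $O'[s]$. So Proposition \ref{linear} gives
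$$h_0^p-h_0=\bar b\,g_0\quad\text{for some }h_0\in\kappa'[s].$$
It follows that $\deg g_0>1$. Hence $v(\pi)\le i(\sigma_0)$ and $c\le c_y$. The opposite inequality follows from \eqref{monotone} and Proposition \ref{herbrand}. So $U(L'/K')=U(L/K)$.

We may now take $\pi=\sigma_0y-y$. If $|E|=p$, then $h_0$ has degree $1$. Its slope lies in $\F_p^\times$, because $g_0(0)=g_0(1)=0$. Comparing the coefficients of $s$ gives $\bar b\,\Theta/[a]\in\F_p^\times$. The last assertion now follows from \eqref{pairing}.
\end{proof}

\begin{sbcor}\label{reduce}
Let $L/K$ be any defectless finite Galois extension, and let $K'$ be as in Lemma \ref{exists}. Then $G'=G$, $P'=P$, the extension $L'/(L')^P$ is simple, and all the sets $U(\sigma)$ are unchanged.
\end{sbcor}

\begin{proof}
Use Lemma \ref{exists} with $K_1=L^P$, and apply Proposition \ref{preserve} to the Galois subextensions of $L/L^P$.
\end{proof}

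\section{Proofs of Theorems \ref{main}--\ref{universal}}\label{s:proof}

\subsection{Proof of Theorem \ref{formula}.}
By (e) we have $G^I\subset P$, and $\sH_1=0$. By Proposition \ref{compare}, it suffices to prove that $v(\sH_\sigma)=U(\sigma)$ for $\sigma\neq1$. By definition, $r\in v(\sH_\sigma)$ means that for some $S$, all $S$-coordinates satisfy $u_y(\sigma)\le r$. So Lemma \ref{disc} gives $U(\sigma)\subset v(\sH_\sigma)$. The opposite inclusion follows from the next claim.

\claim{5} For every finite $S\subset L^\times$ there is an $S$-coordinate $y$ with $u_y(\sigma)\in U(\sigma)$.

\medskip
Apply Theorem \ref{elim} and then Corollary \ref{reduce}. Over the last field the claim holds by Proposition \ref{herbrand}. We descend it one step at a time.

The $Q_x$ can be taken of degree less than $|P|$, so being an $S$-coordinate is a first order condition. The generic step and the steps of type (N) change neither $\GQ$ nor $U(\sigma)$. For them the claim descends because $C'/C$ is elementary. For a step of type (U), Lemma \ref{ultra} gives an $S$-coordinate over $O^*$ with $u_y(\sigma)\in U(\sigma)^*$. Almost all of its components are as required. \qed

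\subsection{Proof of Theorem \ref{universal}.}
For each $L$, let $K_L$ be the field obtained from Theorem \ref{elim} followed by Corollary \ref{reduce}. For $M\subset L$, the extension $MK_L/K_L$ has the same Galois group and wild inertia subgroup as $M/K$. Its totally wild part is simple. By Proposition \ref{herbrand}, a generator $y$ of this part satisfies
$$U(\sigma)=\GQ\cap[u_y(\sigma),\infty),$$
where $U(\sigma)$ is taken for $M/K$.

Let $K^\natural$ be the ultraproduct of the $K_L$, for an ultrafilter containing all the sets $\{L\mid L\supset M\}$. By \L o\'s's theorem the same statements hold for $MK^\natural/K^\natural$, for every $M$. This proves (1). For a simple extension, $\cJ_\tau^\natural$ is generated by $\tau y-y$. So the product in (2) is generated by an element of value $u_y(\sigma)$, and (2) follows from $v(\sH_\sigma)=U(\sigma)$. \qed

\subsection{Proof of Theorem \ref{main}.}
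Every nonzero proper ideal of $A$ has the form $I^d\cap A$, which gives uniqueness. Let $L$ be the fixed field of $\ker\rho$, and put $U=U(L/K)$. We shall prove that
\begin{equation}\label{HA}
U\text{ is the upward closure of }U\cap d^{-1}\Gamma.
\end{equation}
Granting this, let $\sH(\rho)$ be the ideal of $A$ with set of values $dU\cap\Gamma$. Since $v(I^d)=d\,v(I)$, we have $I^d\cap A\supset\sH(\rho)$ if and only if $v(I)\supset U$. Proposition \ref{compare} then gives the theorem.

Property \eqref{HA} descends along a step of type (N), which changes neither $\Gamma$ nor $U$. Suppose that it holds after a step of type (U), and let $r\in U$. By Lemma \ref{ultra} there is $\gamma\in\Gamma'\subset\Gamma^*$ with $\gamma/d\in U^*$ and $\gamma/d\le r$. Almost all components of $\gamma/d$ lie in $U\cap d^{-1}\Gamma$ and are at most $r$. So \eqref{HA} descends here too.

By Theorem \ref{elim} we may therefore assume that $L/K$ is defectless. If $P=\{1\}$, then $0\in U$ and we are done. Otherwise $U=[c,\infty)$ with $c>0$, by \ref{pres} applied to $L/L^P$. We must show that $dc\in\Gamma$. This follows from Claims 6 and 7 below.

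Let $I$ be the ideal with $v(I)=U$. Then $G^I$ is a non-trivial normal subgroup of $G$, so it fixes no nonzero vector of $\rho$.

\claim{6} $dc\in\Gamma\otimes\Z_{(p)}$.

\medskip
The dimension of an irreducible constituent of $\rho|_P$ divides $d$. This constituent is non-trivial on $G^I$, so the extension of $L^P$ which it defines has the same set $U$. The maximal tame extension of $K$ has value group $\Gamma\otimes\Z_{(p)}$. Passing to it preserves $U$ by Lemma \ref{neutral}, and it preserves the absence of defect by \ref{notation}. So we may assume that $K$ has no proper tame extension. Then $G=P$, $d$ is a power of $p$, and $\wt C/\wt K$ is purely inseparable.

Let $K'/K$ be generic. Propositions \ref{kato} and \ref{preserve} give
$$\Big(\sum_j\omega_jw_j\Big)^d\in\wt{K'}.$$
Let $q$ be the least power of $p$ such that $\omega_j^q\in\wt K$ for all $j$, and suppose that $q>d$. Then $\sum_j\omega_j^qw_j^q$ is a $p$-th power in $\wt{K'}$, so $\partial$ kills it. Writing $\mathrm d(\omega_j^q)=\sum_l\lambda_{jl}\dl[t_l]$ with $\lambda_{jl}\in\wt K$, we get
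$$\sum_{j,l}\lambda_{jl}\,w_lw_j^q=0.$$
As $q\ge2$, the monomials $w_lw_j^q$ are distinct. So all $\lambda_{jl}$ vanish, and every $\omega_j^q$ is a $p$-th power in $\wt K$. This contradicts the choice of $q$.

Hence $\omega_j^d\in\wt K$ for all $j$. By \eqref{omega}, one of these elements is nonzero and homogeneous of degree $-dc$. So $dc\in\Gamma$, which proves Claim 6.

\claim{7} $dc\in\Gamma[1/p]$.

\medskip
By Corollary \ref{reduce} we may assume that $\Gamma$ is $p$-divisible and that $L/L^P$ is simple. We use the notation of Section \ref{s:simple} for this extension. Then $G^I=E$ by Proposition \ref{herbrand}.

The inertia subgroup $G_0$ acts on the part of degree $\gamma$ of $\gr L$ through a character whose order is the order of $\gamma$ in $\Gamma_L/\Gamma$. For $\mu\in G_0$ the elements $\mu y$ and $y$ have the same residue class, so $\mu(\delta(\tau))=\delta(\mu\tau\mu^{-1})$. Hence $\prod_{1\neq\tau\in P}\delta(\tau)$ is invariant, and its degree lies in $\Gamma$. Thus $c\equiv i(\sigma_0)$ modulo $\Gamma$. Let $m$ be the order of this class.

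The group $G_0$ acts on $E\cong\delta(E)$ by multiplication by all the $m$-th roots of unity. So $E$ is a vector space over the finite field which they generate, and every orbit of $G_0$ on the non-trivial characters of $E$ has $m$ elements. The trivial character does not occur in $\rho|_E$, and conjugate characters occur with equal multiplicity. Hence $m\mid d$. This proves Claim 7 and the theorem. \qed

\section{Breaks in degree $p^2$}\label{s:ex}

In degree $p$, the break is determined by the ideal $\cJ_\sigma=(\sigma(x)/x-1\mid x\in L^\times)$, and it is non-principal exactly when there is defect \cite[6.1]{KT}. Neither statement extends to degree $p^2$.

\subsection{The base change in Theorem \ref{universal} is needed.}\label{ex1}
This phenomenon is familiar for imperfect residue fields. Over $K=\F_{p^2}(u_1,u_2)((t))$, define $L_1$ by $\alpha_i^p-\alpha_i=u_it^{-p}$ for $i=1,2$, and $L_2$ by $\alpha^{p^2}-\alpha=u_1t^{-p^2}$. Their valuation rings are $A[t\alpha_1,t\alpha_2]$ and $A[t\alpha]$. Both have group $(\Z/p)^2$, and $\cJ_\sigma=(t)$ for all $\sigma\neq1$. But $\sH_\sigma=(t^p)$ for $L_1$, as its subextensions of degree $p$ show, while $\sH_\sigma=(t^{p^2})$ for $L_2$ by Proposition \ref{herbrand}.

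\subsection{Principal breaks do not exclude defect.}
For lower ramification ideals, an example of this kind is due to Kuhlmann (see \cite{N2}). Here is one for the upper filtration.

By \cite[10.3.4, 6.4.1]{KT}, there are a Henselian field $K_0\supset\F_{p^2}$ with value group $\Q$ and an element $g\in K_0$ whose Artin--Schreier extension has $U=(1,\infty)$. By \cite[6.1.2]{KT}, we can choose $g$ and $b\in\Q$ with $-v(g)<b<p$. Let $K=K_0(f)^h$ with the Gauss valuation $v(f)=-b$. Fix $\zeta\in\F_{p^2}\smallsetminus\F_p$ and define $L=K(\alpha_1,\alpha_2)$ by
$$\alpha_1^p-\alpha_1=f,\qquad\alpha_2^p-\alpha_2=\zeta^pf+g.$$
Every subextension of degree $p$ has $U=[b,\infty)$ by \cite[6.2.2]{KT}. So $L/K$ has just one break, and it is principal.

The field $K(\alpha_1)=K_0(\alpha_1)^h$ is log smooth over $K_0$, so over it the class of $g$ still has $U=(1,\infty)$. The class of $\zeta^pf$ equals that of $(\zeta-\zeta^p)\alpha_1$, whose break is $b/p<1$. So their sum has $U=(1,\infty)$. By \cite[6.1.3]{KT}, $L/K(\alpha_1)$ has defect, and therefore so does $L/K$.

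\end{document}
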